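# Integral bending: thin hyperbolic manifold groups in SL(m,ℤ) in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every non-cocompact arithmetic lattice of SO(n,1) virtually embeds as a thin subgroup of SL(m,ℤ) for every m ≥ n+1. More generally, every arithmetic lattice of orthogonal type over a field of degree d does so for every m ≥ d(n+1). These results follow from a bending theorem for arbitrary algebraic ℚ-groups, which needs no integral elements in the centralizer. The same theorem gives a thin closed surface subgroup in every irreducible arithmetic lattice of ℚ-rank at least 2.

## 1. Introduction

A subgroup of a lattice is *thin* if it has infinite index and is Zariski dense in the ambient group. A *thin virtual copy* of a group Γ is a thin subgroup isomorphic to a finite-index subgroup of Γ.

Throughout, n ≥ 2 and F ⊂ ℝ is a totally real number field of degree d. We fix a quadratic form q on $V=F^{n+1}$ that has signature (n,1) and is definite at all other embeddings of F. We also fix a lattice Γ of SO(n,1) commensurable with $\mathrm{SO}(q,\mathcal O_F)$. Such lattices are called *arithmetic of orthogonal type*. They include all arithmetic lattices when n is even. They also include all non-cocompact arithmetic lattices, and for these F = ℚ (see [BL] and [Mo, §6.4]).

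### Previous results

Ballas and Long [BL] proved that infinitely many non-commensurable lattices of SL(n+1,ℝ) contain a thin virtual copy of Γ. Their lattices are unitary groups $\mathrm{SU}(q,\mathcal O_L)$ for quadratic extensions L/F. Their bending parameter is a unit of infinite order, so the construction does not reach SL(n+1,ℤ). Ballas [Ba] considers Gromov–Piatetski-Shapiro lattices, again with unitary targets.

For SL(m,ℤ), the best results I know of use reflection groups. Audibert, Douba, Lee and Marquis [ADLM] find thin virtual copies in SL(m,ℤ) of:

- closed surface groups for all m ≥ 3 (for odd m see also [LT]);
- one closed hyperbolic 3-manifold group for all m ≥ 4;
- one finite-volume hyperbolic 4-manifold group for all m ≥ 5;
- certain closed hyperbolic manifold groups of dimension at most 4, and certain finite-volume ones of dimension at most 8, for large m.

They also record earlier closed examples of dimensions 3 and 4 in SL(4,ℤ) and SL(5,ℤ), respectively. Lee [Le] finds infinitely many non-commensurable thin copies of one fixed closed 3-manifold group in SL(4,ℤ).

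For surface subgroups of other lattices see [Au, EZ, KLM, LY], and for hypersurface subgroups of real hyperbolic lattices see [HJ]. The authors of [ADLM] expect a thin surface subgroup in every irreducible lattice, unless the ambient group is PSL(2,ℝ) up to compact groups.

### New results

**Theorem A.** Each of the following lattices of SL(m,ℝ) contains a thin virtual copy of Γ.

1. SL(m,ℤ), for every m ≥ d(n+1).
2. $\mathrm{SU}(h,\mathcal O_L)$, where L ⊂ ℝ is any quadratic extension of F with exactly two real places, and h is any nondegenerate L/F-Hermitian form of rank m ≥ n+2 that is definite at the other embeddings of F. The case m = n+1, h = q is also allowed.

Each of these lattices contains infinitely many such subgroups, pairwise non-commensurable up to conjugacy in SL(m,ℝ). If Γ is cocompact, they can be taken $P_1$-Anosov.

The case m = n+1, h = q of (2) is the setting of [BL]. Part (1), applied with F = ℚ and with $q=x_1^2+\dots+x_n^2-\sqrt2\,x_{n+1}^2$, gives the following.

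**Corollary.** For every n ≥ 2 and m ≥ n+1, SL(m,ℤ) contains a thin virtual copy of every non-cocompact arithmetic lattice of SO(n,1). For every m ≥ 2n+2, it contains a thin closed hyperbolic n-manifold group.

The method also applies to other targets.

**Theorem B.**

1. Each of the following groups contains a thin virtual copy of Γ:
   - Sp(2g,ℤ), for g ≥ d(n+1);
   - $\mathrm{SU}(q\perp h',\mathcal O_L)$, for any quadratic extension L/F and any nondegenerate Hermitian form h′ of rank ≥ 0;
   - $\mathrm{SO}(q\perp q',\mathcal O_F)$, for any nondegenerate quadratic form q′ of rank ≥ 1, provided the total rank is at least 5.
2. Let G be a connected almost ℚ-simple group of ℚ-rank at least 2. Every arithmetic subgroup of G contains a thin subgroup isomorphic to the fundamental group of a closed hyperbolic surface.

Part (2) confirms the expectation of [ADLM] in ℚ-rank at least 2. It covers, for example, Sp(2g,ℤ) for all g ≥ 2 and all exceptional Chevalley groups over ℤ.

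Both theorems follow from one general statement, for which we need some notation. Scale q so that its bilinear form $(\cdot,\cdot)$ has coefficients in $\mathcal O_F$. Put
$$H=\mathrm{Res}_{F/\mathbb Q}\,\mathrm{Spin}(q).$$
This group is almost ℚ-simple, and H(ℝ) is the product of Spin(n,1) with a compact group. It acts on $V\otimes_{\mathbb Q}\mathbb R$ and, through its first factor, on the hyperboloid $\mathbb H^n$.

Fix $v\in\mathcal O_F^{n+1}$ with $a=(v,v)>0$. If n = 2, we require $v^\perp$ to be anisotropic over F. This is automatic if q is anisotropic. Otherwise q represents every element of F, and we choose a so that $-\det(q)/a$ is not a square. The stabilizer of v is the connected group $H_v=\mathrm{Res}_{F/\mathbb Q}\,\mathrm{Spin}(v^\perp)$.

Fix $o\in\mathbb H^n\cap v^\perp$ and write $\ell(\gamma)=\mathrm{dist}(o,\gamma o)$. Let $\mu_1\ge\mu_2\ge\cdots$ denote the logarithms of the singular values of a matrix.

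**Theorem C (integral bending).** Let $G\subset \mathrm{GL}_M$ be a connected algebraic ℚ-group and φ: H → G a nontrivial ℚ-homomorphism. Let Z be the identity component of the centralizer of $\varphi(H_v)$ in G. Let $G_\varphi$ be the algebraic group generated by the conjugates $z\varphi(H)z^{-1}$, z ∈ Z(ℂ).

Then there are an arithmetic subgroup Γ′ ⊂ H(ℚ), mapping isomorphically onto a torsion-free finite-index subgroup of Γ, and an injective homomorphism
$$\rho:\Gamma'\to G(\mathbb Z)$$
whose image has Zariski closure $G_\varphi$.

Moreover, let π be a real algebraic representation of G and let δ > 0. For a suitable inner product on the space of π, one can choose Γ′ and ρ so that
$$|\mu_j(\pi\rho(\gamma))-\mu_j(\pi\varphi(\gamma))|\le\delta\,\ell(\gamma)\qquad\text{for all }\gamma\in\Gamma'\text{ and all }j.\tag{1}$$

As in [BL], the index of the subgroup is not controlled. It may vary within the infinite families of Theorem A, so we do not recover Lee's result about a fixed group.

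### Method

Bending is due to Thurston and to Johnson–Millson [JM]. The use of congruence subgroups to make hyperplanes disjoint goes back to Millson [Mi]. Kannaka and Kobayashi [KK] bend certain cocompact lattices along many hypersurfaces to maximize the Zariski closure in a real group, with no integrality condition. Our $G_\varphi$ is a variant of their group.

There are two new points. First, we bend by *rational* elements, arranged so that their denominators cancel at a deep congruence level. Second, we prove injectivity for all bending elements in a neighbourhood of 1 that does not depend on the level, even when there are cusps. We can therefore choose the bending elements first and the level afterwards.

We use standard facts on arithmetic groups from [Mo, PR]. Gothic letters denote Lie algebras. We will also use this observation:

(∗) If $\mathfrak g$ is a simple Lie algebra over ℚ and $\mathfrak d\subset\mathfrak g$ is a ℚ-subspace such that $\mathfrak d_{\mathbb C}$ contains a nonzero ideal of $\mathfrak g_{\mathbb C}$, then $\mathfrak d=\mathfrak g$.

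It holds because the Galois group permutes the simple ideals of $\mathfrak g_{\mathbb C}$ transitively.

## 2. Walls and regions

Fix a torsion-free arithmetic subgroup $\Gamma_0\subset H(\mathbb Q)$ that maps into $\Gamma\cap\mathrm{SO}(q,\mathcal O_F)$ and satisfies $\varphi(\Gamma_0)\subset G(\mathbb Z)$. It maps isomorphically onto a finite-index subgroup of Γ.

Let Γ(N) be the finite-index subgroup of those $\gamma\in\Gamma_0$ that act trivially on $(\mathcal O_F/N)^{n+1}$ and satisfy φ(γ) ≡ 1 mod N. Put $\mathcal W=\Gamma(N)v$. The *wall* of $w\in\mathcal W$ is the hyperplane $\mathbb H^n\cap w^\perp$.

**Lemma 1.** There is $N_0$ such that the following hold for all $N\ge N_0$.

- (a) If $w,w'\in\mathcal W$, then either $(w,w')=a$ or their walls are at distance greater than 4.
- (b) Distinct elements of $\mathcal W$ have disjoint walls, and the family of walls is locally finite.
- (c) ℓ(γ) ≥ 1 for every γ ∈ Γ(N) other than 1.

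*Proof.* (a) The number $x=(w,w')-a$ lies in $N\mathcal O_F$. At each non-identity embedding σ the form is definite, so $|\sigma(x)|\le2|\sigma(a)|$ by Cauchy–Schwarz. If x ≠ 0, its norm has absolute value at least $N^d$, so
$$|x|\ge N^d\Big/\prod_{\sigma\ne \mathrm{id}}2|\sigma(a)|.$$
For large N this gives $|(w,w')|>a\cosh4$, which means that the walls are more than 4 apart.

(b) If $(w,w')=a$ and w ≠ w′, then w − w′ is a nonzero null vector. No point of $\mathbb H^n$ is orthogonal to such a vector, so the two walls are disjoint. The elements of $\mathcal W$ whose walls meet a given ball are integral and are bounded at every embedding of F. There are thus finitely many of them.

(c) Only finitely many nontrivial elements of $\Gamma_0$ have ℓ < 1, and each lies in only finitely many Γ(N). ∎

From now on $N\ge N_0$. A *region* is a component of the complement of the walls. By (b), the graph T with regions as vertices and walls as edges is a tree. The vector w orients the corresponding edge, and Γ(N) preserves these orientations. Fix a region $P_*$ whose closure contains o.

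**Lemma 2.** For every k ≥ 1, some finite-index subgroup of Γ(N) has at least k orbits on the set of regions.

*Proof.* Choose k distinct elements of $\mathcal W$, and a multiple N′ of N modulo which they are distinct. Then Γ(N′)\T is a finite connected graph with at least k edges. If it is a tree, it has more than k vertices and we are done.

Otherwise, some edge of this graph lies on a simple cycle, possibly a loop. Let ht(P) be the signed number of lifts of this edge on the path from $P_*$ to P. For γ ∈ Γ(N′) we have
$$\mathrm{ht}(\gamma P)=\mathrm{ht}(P)+\chi(\gamma),$$
where $\chi(\gamma)=\mathrm{ht}(\gamma P_*)$ is a homomorphism to ℤ. Lifting the cycle shows that χ is onto, so ht is onto. The function ht mod k takes k values and is invariant under the finite-index subgroup $\chi^{-1}(k\mathbb Z)$. ∎

**Lemma 3.** If Γ′ has finite index in Γ(N), then the stabilizer in Γ′ of any region P is Zariski dense in H.

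*Proof.* The limit set of Γ(N) is the whole sphere. Hence every open half-space contains a point of Γ(N)o, and such a point lies on a wall. So P is not a half-space, and it is adjacent to at least two walls, say those of w and w′.

Let $\mathfrak d\subset\mathfrak h$ be the Lie algebra of the Zariski closure of the stabilizer. It is defined over ℚ. The group $\Gamma'\cap H_w$ fixes an oriented edge of T at P, so it stabilizes P.

The group $H_w$ is semisimple if n ≥ 3 and is an anisotropic torus if n = 2. By Borel–Harish-Chandra, $\Gamma'\cap H_w$ projects to a lattice in $\mathrm{SO}(w^\perp)\cong\mathrm{SO}(n-1,1)$. This lattice is Zariski dense, by Borel density if n ≥ 3 and because it is infinite if n = 2. Thus the projection of $\mathfrak d_{\mathbb R}$ to $\mathfrak{so}(n,1)$ contains $\mathfrak{so}(w^\perp)$, and likewise $\mathfrak{so}(w'^\perp)$.

These two distinct subalgebras generate $\mathfrak{so}(n,1)$. For n ≥ 3, each of them is maximal. For n = 2, they would otherwise lie in a common Borel subalgebra. The two walls would then share an endpoint, and the F-line $w^\perp\cap w'^\perp$ would be isotropic, contrary to the choice of v.

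So $\mathfrak d_{\mathbb R}$ projects onto $\mathfrak{so}(n,1)$, and some simple ideal of a Levi factor of $\mathfrak d_{\mathbb R}$ projects isomorphically. This ideal is noncompact and simple, so it projects trivially to the compact factors of $\mathfrak h_{\mathbb R}$. Hence $\mathfrak d_{\mathbb R}$ contains the ideal $\mathfrak{so}(n,1)$ of $\mathfrak h_{\mathbb R}$. Now apply (∗). ∎

## 3. Bending by a colouring

Let Γ′ have finite index in Γ(N). A *colouring* is a Γ′-invariant map z from the set of regions to Z(ℚ), with $z(P_*)=1$. It takes finitely many values.

Suppose P and P′ are adjacent along the wall of w. Choose g ∈ H(ℝ) with gv = w in $V\otimes_{\mathbb Q}\mathbb R$, and put
$$A(P,P')=\varphi(g)\,z(P)^{-1}z(P')\,\varphi(g)^{-1}.$$
This does not depend on g, because Z centralizes $\varphi(H_v)$. Also $A(P',P)=A(P,P')^{-1}$.

Multiplying along paths in the tree T defines A for all pairs of regions. We have
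$$A(P,P')A(P',P'')=A(P,P''),\qquad A(\gamma P,\gamma P')=\varphi(\gamma)A(P,P')\varphi(\gamma)^{-1}$$
for γ ∈ Γ′. It follows that
$$\rho(\gamma)=A(P_*,\gamma P_*)\,\varphi(\gamma)$$
is a homomorphism from Γ′ to G(ℝ).

**Proposition 4.** Let D be a positive integer such that $Dz(P)$ and $Dz(P)^{-1}$ are integer matrices for every P. If $D^2$ divides N, then ρ(Γ′) ⊂ G(ℤ).

*Proof.* Let $P_*=P_0,P_1,\dots,P_r=\gamma P_*$ be a path in T. Let its i-th edge be the wall of $\gamma_iv$, with $\gamma_i\in\Gamma(N)$. Put $\gamma_0=1$, $\gamma_{r+1}=\gamma$ and $z_i=z(P_i)$. Then $z_0=z_r=1$, so regrouping the factors gives
$$\rho(\gamma)=\Big(\prod_{i=1}^r\varphi(\gamma_i)z_{i-1}^{-1}z_i\varphi(\gamma_i)^{-1}\Big)\varphi(\gamma)=\prod_{i=0}^{r}z_i\,\varphi(\gamma_i^{-1}\gamma_{i+1})\,z_i^{-1}.\tag{2}$$
Write $\varphi(\gamma_i^{-1}\gamma_{i+1})=1+NB_i$ with $B_i$ an integer matrix. The i-th factor on the right is $1+Nz_iB_iz_i^{-1}$, which is integral. So ρ(γ) is integral, and so is its inverse $\rho(\gamma^{-1})$. ∎

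**Proposition 5.** The Zariski closure J of ρ(Γ′) is the group generated by the subgroups $H^P=z(P)\varphi(H)z(P)^{-1}$.

*Proof.* A group generated by closed connected subgroups is closed, so (2) gives one inclusion.

If γ ∈ Γ′ stabilizes P, the identities for A give
$$\rho(\gamma)=A(P_*,P)\,\varphi(\gamma)\,A(P_*,P)^{-1}.$$
By Lemma 3, for every region P,
$$A(P_*,P)\,\varphi(H)\,A(P_*,P)^{-1}\subset J.\tag{3}$$

We prove, by induction on the distance from $P_*$ in T, that
$$H^P\subset J\quad\text{and}\quad A(P_*,P)\in J\,z(P).$$
For $P=P_*$ this follows from (3). Suppose it holds for P, say $A(P_*,P)=jz(P)$. Let P′ be adjacent to P along the wall of βv, with β ∈ Γ(N). Then
$$A(P_*,P')=j\,\big(z(P)\varphi(\beta)z(P)^{-1}\big)\,z(P')\varphi(\beta)^{-1}=j'z(P')\varphi(\beta)^{-1}$$
with j′ ∈ J. Now (3) for P′ gives $H^{P'}\subset J$. Finally, $z(P')\varphi(\beta)^{-1}\in H^{P'}z(P')$, so $A(P_*,P')\in Jz(P')$. ∎

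## 4. Estimates independent of the level

In a cusp, a ball of radius 2 can meet arbitrarily many walls. The next lemma shows that their contributions nearly cancel.

**Lemma 6.** Let Ω be a neighbourhood of 1 in G(ℝ). There is a neighbourhood U of 1 in Z(ℝ), independent of $N\ge N_0$ and of Γ′, with the following property. For every colouring with values in U, every g ∈ H(ℝ), and all regions P, P′ whose closures meet the closed ball B(go,2),
$$\varphi(g)^{-1}A(P,P')\varphi(g)\in\Omega.$$

*Proof.* Let $P=P_0,\dots,P_r=P'$ be the geodesic in T, with edges $w_1,\dots,w_r\in\mathcal W$. Put $z_i=z(P_i)$. We may assume r ≥ 1. Each of these walls separates P from P′, so it meets B(go,2).

The group $H_v(\mathbb R)$ is transitive on the wall of v. So there is $g_1\in H(\mathbb R)$ with $g_1v=w_1$ and $g_1o\in B(go,2)$. The element $g^{-1}g_1$ lies in the fixed compact set $\{y\in H(\mathbb R):\ell(y)\le2\}$. It therefore suffices to show that
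$$A_1=\varphi(g_1)^{-1}A(P,P')\varphi(g_1)$$
tends to 1 as U shrinks, uniformly in all the other data. If r = 1, then $A_1=z_0^{-1}z_1$ and this is clear.

Suppose r ≥ 2. The walls are within distance 4 of each other, so $(w_i,w_j)=a$ for all i, j by Lemma 1(a). The vectors $w_i-w_1$ are therefore null, mutually orthogonal, and orthogonal to $w_1$. In particular q is isotropic, which forces F = ℚ and H(ℝ) = Spin(n,1).

A totally isotropic subspace of $\mathbb R^{n,1}$ has dimension at most one. Hence
$$g_1^{-1}w_i=v+s_ie,\qquad s_i\in\mathbb R,\quad s_1=0,$$
for a single vector e in the compact set
$$\mathcal E=\{e:(e,e)=(e,v)=0,\ (e,o)=-1\}.$$

The hyperplane orthogonal to v + se is the level set $\{f_e=s\}$ of the function $f_e(x)=-(x,v)/(x,e)$ on $\mathbb H^n$. The hyperplanes $\{f_e=s_i\}$ all meet B(o,4). Thus
$$|s_i|\le S:=\max\{|f_e(x)|:e\in\mathcal E,\ x\in B(o,4)\}.$$
For 1 < i < r, the i-th wall separates the (i−1)-st from the (i+1)-st. So the sequence $(s_i)$ is monotone. With $t_i=s_{i+1}-s_i$, we obtain $\sum t_i=s_r$ and $\sum|t_i|\le S$.

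Define $Y_e\in\mathfrak{so}(n,1)$ by $Y_ex=\big((x,v)e-(x,e)v\big)/a$. Then $\exp(sY_e)v=v+se$. Put $Y=d\varphi(Y_e)$. We get
$$A_1=\prod_{i=1}^r\exp(s_iY)\,z_{i-1}^{-1}z_i\,\exp(-s_iY)=z_0^{-1}\Big(\prod_{i=1}^{r-1}\exp(t_i\,z_iYz_i^{-1})\Big)z_r\exp(-s_rY).\tag{4}$$

By compactness of $\mathcal E$, the operator norm of Y is at most a fixed constant R. Given 0 < ε ≤ 1, we may shrink U so that $\|uYu^{-1}-Y\|\le\varepsilon$ for all u ∈ U and $e\in\mathcal E$. Then
$$\|\exp(t_iz_iYz_i^{-1})-\exp(t_iY)\|\le\varepsilon|t_i|\exp\big((R+1)|t_i|\big).$$
Replacing the factors one at a time gives
$$\Big\|\prod_{i=1}^{r-1}\exp(t_iz_iYz_i^{-1})-\exp(s_rY)\Big\|\le\varepsilon S\exp\big((R+1)S\big).$$
This bound does not depend on r. Since $z_0,z_r\in U$ and $\|\exp(\pm s_rY)\|\le\exp(RS)$, equation (4) shows that $A_1\to1$ uniformly. ∎

The next lemma is a standard invariant cone argument.

**Lemma 7.** Let X be a symmetric operator on a Euclidean space, with largest eigenvalue ω, and let δ > 0. There is η > 0 such that
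$$\big|\log\|b_1e^{tX}\cdots b_re^{tX}\|-\omega rt\big|\le\delta r$$
whenever r ≥ 1, t ≥ 1 and $\|b_i-1\|\le\eta$ for all i.

*Proof.* Subtracting a scalar from X, assume ω = 0. The norm of the product is at most $(1+\eta)^r$.

Write $x=x_++x_-$ with $x_+\in\ker X$ and $x_-\perp\ker X$. There is θ ∈ (0,1) such that $\|e^{tX}x_-\|\le\theta\|x_-\|$ for all t ≥ 1. If $\|x_-\|\le\|x_+\|$ and $y=b_ie^{tX}x$, then
$$\|y_+\|\ge(1-2\eta)\|x_+\|,\qquad\|y_-\|\le(\theta+2\eta)\|x_+\|.$$
When 4η ≤ 1−θ, it follows that $\|y_-\|\le\|y_+\|$. Iterating from a unit vector of ker X shows that the product has norm at least $(1-2\eta)^r$. Now take η small. ∎

**Proposition 8.** Given π and δ, there is a neighbourhood U of 1 in Z(ℝ), independent of $N\ge N_0$ and of Γ′, such that every colouring with values in U gives an injective ρ satisfying (1).

*Proof.* Let K be the stabilizer of o in H(ℝ). Let exp(tX) be a group of transvections along a unit-speed geodesic through o. By Weyl's unitary trick, choose an inner product for which πφ(K) is orthogonal and d(πφ)(X) is symmetric. The exterior powers of π inherit these properties.

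Let γ ∈ Γ′ be nontrivial and put ℓ = ℓ(γ). By Lemma 1(c), ℓ ≥ 1. Write $\gamma=k\exp(\ell X)k'$ with k, k′ ∈ K. Put
$$r=\lfloor\ell\rfloor,\qquad t=\ell/r\in[1,2],\qquad g_i=k\exp(itX).$$
Choose regions $Q_i$ with $g_io\in\overline{Q_i}$, taking $Q_0=P_*$ and $Q_r=\gamma P_*$. Set
$$b_i=\varphi(g_{i-1})^{-1}A(Q_{i-1},Q_i)\varphi(g_{i-1}).$$
Then
$$\rho(\gamma)=\varphi(k)\,b_1\varphi(\exp tX)\cdots b_r\varphi(\exp tX)\,\varphi(k').$$
By Lemma 6, the choice of U alone makes all the $b_i$ as close to 1 as we wish.

Apply Lemma 7, with δ/2 in place of δ, in each of the finitely many representations $\wedge^j\pi$. If $\omega_j$ is the largest eigenvalue of X in that representation, then $\log\|\wedge^j\pi\varphi(\gamma)\|=\omega_j\ell$. Hence
$$\big|\log\|\wedge^j\pi\rho(\gamma)\|-\log\|\wedge^j\pi\varphi(\gamma)\|\big|\le\delta\ell/2.$$
Since $\log\|\wedge^jg\|=\mu_1(g)+\dots+\mu_j(g)$, this proves (1).

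For injectivity, use the defining representation $G\subset\mathrm{GL}_M$. The map dφ is injective, because $\mathfrak h$ is simple over ℚ. So dφ(X) is nonzero, traceless, and symmetric for a suitable inner product. Its largest eigenvalue ω is therefore positive. Shrink U so that (1) also holds for this representation with δ = ω/2. Then $\mu_1(\rho(\gamma))\ge\omega\ell(\gamma)/2>0$ for every γ ≠ 1. ∎

## 5. Proof of Theorem C

We make the choices in the following order.

**The neighbourhood.** Take an open U as in Proposition 8.

**The colours.** For a connected linear algebraic ℚ-group, the rational points are dense in the real points [PR, Theorem 7.7]. So U ∩ Z(ℚ) is dense in U, and hence Zariski dense in Z.

Choose a finite set $C\subset U\cap Z(\mathbb Q)$ containing 1 such that the closed connected group
$$J=\langle c\,\varphi(H)c^{-1}:c\in C\rangle$$
has the largest possible dimension. By maximality, $u\varphi(H)u^{-1}\subset J$ for every u ∈ U ∩ Z(ℚ). This is a Zariski closed condition on u, so it holds on all of Z. Hence $J=G_\varphi$. In particular, $G_\varphi$ is defined over ℚ.

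**The level.** Let D be a common denominator for the entries of the matrices $c^{\pm1}$, c ∈ C. Take $N\ge N_0$ divisible by $D^2$.

**The subgroup.** By Lemma 2, choose Γ′ of finite index in Γ(N) with at least |C| orbits of regions. There is then a colouring with image exactly C.

The resulting ρ takes values in G(ℤ) by Proposition 4. Its image has Zariski closure $G_\varphi$ by Proposition 5. It is injective and satisfies (1) by Proposition 8. ∎

For the applications, let $\mathfrak l\subset\mathfrak g$ be the subalgebra generated by $d\varphi(\mathfrak h)$ and the centralizer $\mathfrak z$ of $d\varphi(\mathfrak h_v)$. Since $H_v$ is connected, $\mathfrak z$ is the Lie algebra of Z. The condition $\mathfrak l=\mathfrak g$ can be checked over ℂ.

**Corollary 9.** Suppose G is almost ℚ-simple, dim G > dim H, and $\mathfrak l=\mathfrak g$. Then ρ(Γ′) is thin in G(ℤ).

*Proof.* Both φ(H) and Z normalize $G_\varphi$. So the Lie algebra of $G_\varphi$ is a nonzero ideal of $\mathfrak g$ defined over ℚ, and $G_\varphi=G$.

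Suppose ρ(Γ′) had finite index in G(ℤ). Then a lattice of $\mathrm{SO}(n,1)^\circ$ would be isomorphic to an irreducible lattice in the adjoint group of the noncompact part of $G(\mathbb R)^\circ$. By Mostow–Prasad–Margulis rigidity [Mo, Theorem 15.1.2], these two Lie groups would be isomorphic. (In the case that rigidity excludes, both are PSL(2,ℝ), so the conclusion still holds.)

Then $d\varphi(\mathfrak{so}(n,1))$ would be the noncompact ideal of $\mathfrak g_{\mathbb R}$. By (∗) we would have $d\varphi(\mathfrak h)=\mathfrak g$, contradicting dim G > dim H. ∎

## 6. Proof of Theorem A

**Lemma 10.** Let $W=V_1\oplus\dots\oplus V_r\oplus W_0$ be a complex vector space. Suppose each $V_i$ carries a nondegenerate quadratic form and a non-null vector $v_i$. Then $\mathfrak{sl}(W)$ is generated by $\bigoplus\mathfrak{so}(V_i)$ together with the centralizer in $\mathfrak{sl}(W)$ of $\bigoplus\mathfrak{so}(v_i^\perp)$.

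*Proof.* Let $\mathfrak m$ be the subalgebra they generate. Choose a basis of W consisting of a basis of $W_0$ and, for each i, an orthonormal basis of $V_i$ containing a multiple of $v_i$. Call an index *special* if its basis vector lies in $W_0$ or is a multiple of some $v_i$.

If s and t are special, the matrix unit $E_{st}$ commutes with $\bigoplus\mathfrak{so}(v_i^\perp)$. So $E_{st}\in\mathfrak m$ when s ≠ t. Also $E_{ss}$ differs from an element of $\mathfrak m$ by a scalar, so it normalizes $\mathfrak m$.

Let s be the special index of $V_i$ and j another index of $V_i$. Then $\mathfrak m$ contains
$$E_{sj}-E_{js}\quad\text{and}\quad[E_{ss},E_{sj}-E_{js}]=E_{sj}+E_{js}.$$
Thus the pairs {j,k} with $E_{jk},E_{kj}\in\mathfrak m$ form a connected graph on the set of all indices. Taking brackets along paths gives every off-diagonal matrix unit, and these generate $\mathfrak{sl}(W)$. ∎

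**Part (1).** Identify $\mathbb Q^m$ with $V\oplus\mathbb Q^{m-d(n+1)}$, and let H act trivially on the second summand. This defines $\varphi:H\to\mathrm{SL}_m$. Over ℂ we have
$$V\otimes_{\mathbb Q}\mathbb C=\bigoplus_\sigma V_\sigma,\qquad\mathfrak h_{\mathbb C}=\bigoplus_\sigma\mathfrak{so}(V_\sigma),\qquad(\mathfrak h_v)_{\mathbb C}=\bigoplus_\sigma\mathfrak{so}(\sigma(v)^\perp),$$
where σ runs over the embeddings of F. Lemma 10 gives $\mathfrak l=\mathfrak g$, and Corollary 9 applies.

**Part (2).** We first show that, after scaling, $h\cong q\perp h'$, where q is regarded as a Hermitian form. We may assume m ≥ n+2. Scale h by an element of $F^\times$ so that it has the same sign as q at each non-identity embedding. This does not change SU(h). Diagonalize q as $\langle a_0,\dots,a_n\rangle$.

Let $h_1$ be a nondegenerate subform of h of rank at least 2. The function $x\mapsto h_1(x,x)$ is a quadratic form over F in at least four variables. It is indefinite at the identity embedding, where L splits, and it has the sign of $a_i$ at the other embeddings. By Hasse–Minkowski it represents $a_i$. We can therefore split off $\langle a_0\rangle,\dots,\langle a_n\rangle$ in turn, since the ranks involved are m, m−1, …, m−n ≥ 2.

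Now let $G=\mathrm{Res}_{F/\mathbb Q}\mathrm{SU}(h)$, and let φ be induced by SO(q) ⊂ SU(q ⊥ h′). Over ℂ, dφ is a direct sum of d block embeddings $\mathfrak{so}_{n+1}\subset\mathfrak{sl}_m$. Lemma 10, applied to each summand, gives $\mathfrak l=\mathfrak g$. So Corollary 9 applies. The projection from $G(\mathbb R)=\mathrm{SL}(m,\mathbb R)\times\mathrm{SU}(m)^{d-1}$ to SL(m,ℝ) is injective on G(ℚ) and preserves Zariski density. This gives the required thin subgroup.

**The Anosov property.** In both parts, let π be the natural representation of G(ℝ) on $\mathbb R^m$. On Spin(n,1), πφ is the sum of the standard representation and a trivial one. So $\mu_1(\pi\varphi(\gamma))=\ell(\gamma)$ and $\mu_2(\pi\varphi(\gamma))=0$. Take δ < 1/2. By (1),
$$|\mu_1(\pi\rho(\gamma))-\ell(\gamma)|\le\delta\ell(\gamma),\qquad|\mu_2(\pi\rho(\gamma))|\le\delta\ell(\gamma).\tag{5}$$
If Γ is cocompact, then $\mu_1-\mu_2$ grows at least linearly in word length. This condition characterizes $P_1$-Anosov representations [KLP, BPS].

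**Infinitely many classes.** Let $\lambda_1\ge\lambda_2\ge\cdots$ be the logarithms of the moduli of the eigenvalues. For a Zariski dense subgroup Δ ⊂ SL(m,ℝ), put
$$\kappa(\Delta)=\sup\{|\lambda_2(g)|/\lambda_1(g):g\in\Delta,\ \lambda_1(g)>0\}.$$
This number is unchanged by conjugation and by passing to a finite-index subgroup.

By Benoist's theorem [Be], the closed cone spanned by the vectors $(\lambda_j(g))_j$, g ∈ Δ, has nonempty interior in the trace-zero hyperplane. Hence κ(Δ) > 0.

On the other hand, apply (5) to $\gamma^k$, divide by k, and let k → ∞. This gives $\kappa(\pi\rho(\Gamma'))\le\delta/(1-\delta)$. Letting δ → 0 produces infinitely many distinct values of κ, and so infinitely many classes. ∎

## 7. Proof of Theorem B

By Corollary 9, it suffices in each case to give φ with $\mathfrak l=\mathfrak g$.

**Part (1).** For Sp(2g,ℤ), let $W=V\oplus\mathbb Q^{g-d(n+1)}$, and let H act on the symplectic space $W\oplus W^*$. Then
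$$\mathfrak g=\mathfrak{gl}(W)\oplus\mathrm{Sym}^2W\oplus\mathrm{Sym}^2W^*.$$
By Lemma 10, $\mathfrak l$ contains $\mathfrak{sl}(W)$. Each of the last two summands is irreducible under $\mathfrak{sl}(W)$ and contains a nonzero $H_v$-fixed vector, namely the square of a fixed vector of W or $W^*$. So both summands lie in $\mathfrak l$, and they generate $\mathfrak g$.

For the unitary groups, the Lie algebra computation in Theorem A(2) applies unchanged. It used no assumption on the real places of L or on the signatures of h′.

For the orthogonal groups, take $G=\mathrm{Res}_{F/\mathbb Q}\mathrm{SO}(q\perp q')$, and let V′ be the space of q′. Identify $\mathfrak g$ with $\wedge_F^2(V\oplus V')$. Then $\mathfrak l$ contains $\wedge^2V$ and $\wedge^2(Fv\oplus V')$. For $x\in v^\perp\subset V$ and y ∈ V′, the bracket $[x\wedge v,v\wedge y]$ is a fixed nonzero multiple of $x\wedge y$. So $\mathfrak l=\mathfrak g$.

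**Part (2).** Take F = ℚ and q = ⟨1,1,−3⟩. This form is anisotropic, so Γ′ is a closed hyperbolic surface group. Passing to finite-index subgroups preserves Zariski density, so it is enough to treat G(ℤ).

It suffices to find a nontrivial ℚ-homomorphism φ: Spin(q) → G such that Ad∘φ factors through SO(q). In that case, every irreducible $\mathfrak h_{\mathbb C}$-submodule of $\mathfrak g_{\mathbb C}$ has odd dimension. It therefore contains a nonzero vector of weight zero for the Cartan subalgebra $\mathfrak h_v$. This vector lies in $\mathfrak z_{\mathbb C}$ and generates the submodule, so $\mathfrak l=\mathfrak g$.

We construct φ by a variant of the split subgroup construction of Borel and Tits [BT]. Let $\mathfrak s$ be the Lie algebra of a maximal ℚ-split torus of G. Its relative root system Φ is irreducible, possibly non-reduced, and of rank at least 2. Let $\mathfrak g_\alpha$ denote the weight spaces.

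*Triples.* For α ∈ Φ, choose $0\ne x_\alpha\in\mathfrak g_\alpha$. By Jacobson–Morozov it lies in an $\mathfrak{sl}_2$-triple over ℚ. Let $t_\alpha$ be the $\mathfrak g_0$-component of the semisimple element of this triple. Then $[t_\alpha,x_\alpha]=2x_\alpha$ and $t_\alpha\in[x_\alpha,\mathfrak g]$. By Morozov's lemma, there is a triple $(x_\alpha,t_\alpha,y_\alpha)$. Replacing $y_\alpha$ by its component of weight −α, we may assume $y_\alpha\in\mathfrak g_{-\alpha}$.

The element $t_\alpha$ is tangent to a ℚ-split torus and commutes with $\mathfrak s$. By maximality, $t_\alpha\in\mathfrak s$. By invariance of the Killing form, $t_\alpha=[x_\alpha,y_\alpha]$ is orthogonal to ker α. Since also $\alpha(t_\alpha)=2$, it is the coroot of α.

*Rank two subalgebras.* Let α, β ∈ Φ be linearly independent, with α−β ∉ Φ. Then $[x_\alpha,y_\beta]=[x_\beta,y_\alpha]=0$. In particular, $x_\beta$ is a lowest weight vector for the α-triple, so
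$$(\mathrm{ad}\,x_\alpha)^{1-\beta(t_\alpha)}x_\beta=0.$$
The remaining Serre relations follow in the same way. We obtain a nonzero ℚ-homomorphism to $\mathfrak g$ from the split Lie algebra with the Cartan matrix of α, β. It integrates to the simply connected split group. There are two cases.

*Case 1: Φ is not $B_2$ or $BC_2$.* We can choose α, β of type $A_2$. If Φ is $G_2$, take two long roots at angle 120°. Otherwise, take two simple roots joined by a simple edge. This gives a nontrivial homomorphism $\mathrm{SL}_3\to G$. Let φ be its composite with Spin(q) → SO(q) ⊂ SL₃.

*Case 2: Φ is $B_2$ or $BC_2$.* Let α, β be the simple roots. We get a nontrivial homomorphism from the split group Spin₅ to G. All its weights on $\mathfrak g$ are integer combinations of α and β, so its action on $\mathfrak g$ factors through the adjoint group SO₅. The form q ⊥ ⟨−1,−1⟩ has Witt index 2, so its spin group is the split Spin₅. Let φ be the restriction to Spin(q). Then Ad∘φ factors through SO(q) ⊂ SO₅. ∎
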